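\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Uniqueness of SYZ fibres and tropical limits of special Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ep}{\epsilon}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\maketitle

\begin{abstract}
We show that on the generic region of any polarised maximal degeneration of Calabi-Yau manifolds, the SYZ tori are the only special Lagrangian cycles below a sharp mass threshold, even when arbitrary singularities and multiplicities are allowed. On threefolds, special Lagrangians in a fixed homology class either meet every SYZ torus, or subconverge over the generic region, up to whole fibres, to a union of tropical surfaces and curves.
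\end{abstract}

\section{Introduction}

This paper concerns the uniqueness half of the Strominger-Yau-Zaslow (SYZ) conjecture. In \cite{SYZ} the mirror of a Calabi-Yau (CY) manifold is built from the moduli space of \emph{all} special Lagrangian cycles in a torus class. The existence of a special Lagrangian torus fibration on the generic region is now known. Li \cite{LiNA} reduced it to a comparison property in non-archimedean geometry, and he derived a sufficient form of that property \cite{LiVal} from the valuative independence theorem of Blum and Liu \cite{BL}. These works produce one family of tori, which leaves the following open.

\begin{que}\label{question}
Near a maximal degeneration, are these tori the only special Lagrangian cycles in their class that meet the generic region? Do special Lagrangians in other classes become tropical, like the subvarieties of the mirror to which they should correspond?
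\end{que}

We answer the first question in all dimensions, and the second for threefolds. The setting is as follows (see section \ref{semiflat} for details).

\begin{itemize}
\item $X_t$ is a polarised algebraic maximal degeneration of CY manifolds of dimension $n\geq 2$, with a semistable snc model, as in \cite{LiNA}. It carries the Ricci-flat metric $\omega_t$ and the holomorphic volume form $\Omega_t$.

\item $B$ is the open subset of full measure in the essential skeleton over which $\omega_t$ is known to be asymptotically semiflat, with real Monge-Amp\`ere potential $\phi$. Over any compact $K\subset B$ there is a special Lagrangian torus fibration $\pi_t$ for small $t$. Its fibres have real homology class $\gamma$. For large $K$ they fill an arbitrarily large fraction of the volume.

\item A \emph{special Lagrangian cycle} of phase $\theta$ is an integral $n$-current $S$ in $X_t$ without boundary, calibrated by $\re(e^{-\ii\theta}\Omega_t)$. Its \emph{normalised period} is
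\[
Z(S)=\frac{\int_S\Omega_t}{\int_\gamma\Omega_t}.
\]
This depends only on the homology class, and $|Z(S)|$ is the mass of $S$ divided by the volume of a fibre.
\end{itemize}

Our first result is a gap theorem.

\begin{thm}\label{gapthm}
For every compact $K\subset B$ there is $c>0$ such that the following holds for all sufficiently small $t$. If a special Lagrangian cycle $S$ in $X_t$ satisfies
\[
|Z(S)|\leq c\,|\log|t||^2,\qquad |\im Z(S)|\leq c\,|\log|t||,
\]
then over a neighbourhood of $K$ it is a finite, possibly empty, integer combination of fibres of $\pi_t$.
\end{thm}

The hypothesis is purely homological, and the conclusion is exact at finite $t$. It covers the classes $m\gamma$ with $m\leq c|\log|t||^2$, so these multiples of a fibre have no branched deformations. For $m=1$ it gives a Riemannian characterisation of the SYZ fibration.

\begin{cor}\label{uniquecor}
For small $t$, every point of $\pi_t^{-1}(K)$ lies on exactly one mass minimising integral cycle in the class $\gamma$, namely the fibre of $\pi_t$. In particular, any fibration of $X_t$ by special Lagrangian cycles in the class $\gamma$, however singular, agrees with $\pi_t$ over $K$.
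\end{cor}

We next allow the constant $c$ to be large. The \emph{shadow} of $S$ is the smallest closed subset of the base outside which $S$ is a locally finite combination of fibres. If $Z(S)\notin\R$, this is simply $\pi_t(\supp S)$. A \emph{tropical $j$-cycle} in an open subset of $B$ is a closed subset which is locally a finite $j$-dimensional polyhedral complex, with rational slopes in the symplectic affine coordinates $y=\nabla\phi$, and with positive integer weights satisfying the balancing condition. For $j=1,2$ we speak of tropical curves and surfaces.

\begin{thm}\label{tropthm}
Let $t_i\to0$, and let $S_i$ be special Lagrangian cycles in $X_{t_i}$ such that for some constant $\Lambda$,
\begin{equation}\label{periodbound}
|Z(S_i)|\leq \Lambda|\log|t_i||^2,\qquad |\im Z(S_i)|\leq \Lambda|\log|t_i||.
\end{equation}
Then there are a tropical surface $C_2$ in $B$ and a tropical curve $C_1$ in $B\setminus C_2$, either of which may be empty, such that along a subsequence the shadows of $S_i$ converge to $C_2\cup C_1$.
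\end{thm}

The convergence is in the local Hausdorff sense: every point of $C_2\cup C_1$ is a limit of points of the shadows, and every compact subset of $B\setminus(C_2\cup C_1)$ is eventually disjoint from the shadows. The growth rates in both theorems are optimal (section \ref{sharp}). In dimension three, Hodge theory supplies the hypothesis (\ref{periodbound}).

\begin{cor}\label{threefoldcor}
Let $n=3$, let $t_i\to0$ in a fixed sector, and let $S_i$ be special Lagrangian cycles in a fixed class $\Gamma\in H_3(X_t,\Z)$. If $\Gamma\cdot\gamma\neq0$, then $S_i$ meets every fibre of $\pi_{t_i}$. If $\Gamma\cdot\gamma=0$, the conclusion of Theorem \ref{tropthm} holds.
\end{cor}

The closest earlier work is the following.

\begin{itemize}
\item McLean \cite{McLean} describes the $C^1$-small deformations of a special Lagrangian. Thomas and Yau \cite{TY} prove uniqueness in a Hamiltonian isotopy class under Floer theoretic assumptions. Abouzaid and Imagi \cite{AI} treat Floer unobstructed immersed special Lagrangians confined to a small neighbourhood of one with abelian fundamental group. They also show that unobstructedness cannot be dropped in general; see \cite{He} for other branched deformations. Theorem \ref{gapthm} assumes no smoothness, unobstructedness or confinement. It uses instead that the fibres are nearly flat.

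\item Mikhalkin \cite{Mikhalkin} and Matessi \cite{Matessi} lift tropical varieties to Lagrangians. Chiu, Li and Lin \cite{CLL} lift locally planar tropical curves to special Lagrangians in $T^*T^n$. Theorem \ref{tropthm} goes in the converse direction, as Parker's thesis \cite{Parker} does for holomorphic curves.

\item Li \cite{LiCal} studies special Lagrangian cycles of phase $-\pi/2$ in the semiflat model whose volume grows along one base direction only. He describes their adiabatic limits through lattice valued rectifiable $1$-currents and gradient graphs. This corresponds to the range $|Z|=O(|\log|t||)$ of Theorem \ref{tropthm}, and we claim no novelty for the appearance of graphs there, or for the use of lattice valued currents. The new points are the exact gap theorem, the two-dimensional limits, and the control of the lower dimensional part of the limit, which the leading order currents do not see.
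\end{itemize}

\begin{rmk}
All our results concern the generic region. They say nothing about singular SYZ fibres, or about cycles which stay outside that region. The papers \cite{LiNA,LiVal,BL} enter only through the facts recalled in section \ref{semiflat}.
\end{rmk}

The proofs rest on a pointwise identity. Let $\tau$ measure the tilt of a special Lagrangian plane away from the fibre. Then $\tau^2-\sin^2\theta$ is the value on that plane of a form with at least two base directions. This form is closed up to an error which is itself a small multiple of $\tau^2$, so the error can be absorbed, and this is why the conclusion is exact. Integration along the fibres turns the closed part into a pairing with integral cycles of dimension at least two in the base. If these cycles are small, the isoperimetric inequality forces the tilt to decay exponentially, and $S$ falls apart into fibres. If they are not small, the same identity shows that their limit is positive, hence polyhedral.

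Section \ref{background} collects the background. Section \ref{tiltsection} develops the tilt estimates and proves the gap theorem. Section \ref{tropsection} treats tropical limits. Section \ref{further} discusses sharpness and open problems.

\begin{Notation}
We write $\ep=2\pi/|\log|t||$ and $T_\ep=\R^n/\ep\Z^n$. The mass measure of a current $T$ is $\|T\|$. For $I\subset\{1,\dots,n\}$, the form $*d\xi_I$ is the signed product of the $d\xi_a$ with $a\notin I$ such that $d\xi_I\wedge *d\xi_I=d\xi:=d\xi_1\wedge\dots\wedge d\xi_n$. The constants $C,c$ are positive and independent of $t$ and $S$.
\end{Notation}

\section{Analytic backgrounds}\label{background}

\subsection{The semiflat asymptote}\label{semiflat}

An $n$-dimensional face of the essential skeleton corresponds to a point of the central fibre where $t=z_0\cdots z_n$. Near that point the logarithm map $\Log$ is given by $x_a=\log|z_a|/\log|t|$ for $1\leq a\leq n$. Up to a factor depending only on $t$, we have $\Omega_t=u\,d\log z_1\wedge\dots\wedge d\log z_n$. Here $u$ is a holomorphic unit, whose modulus at the point does not depend on the face \cite[section 3.1]{LiNA}.

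\begin{thm}[\cite{LiNA,LiVal,BL}]\label{input}
There are an open subset $B$ of full Lebesgue measure in the union of the open $n$-dimensional faces, and a smooth function $\phi$ on $B$ with $D^2\phi>0$ and $\det D^2\phi$ constant, with the following property. Let $\omega_t$ be the CY metric in the polarisation class divided by $|\log|t||$. For any open $V\Subset B$ and small $t$, we can write $\omega_t=dd^c\phi_t$ on $\Log^{-1}(V)$, where $\phi_t-\phi\circ\Log\to0$ in every $C^k$-norm with respect to the coordinates $\log z_a/\log|t|$.
\end{thm}

We use the holomorphic coordinates
\[
w_a=\ii\,\frac{\log z_a}{\log|t|}=\xi_a+\ii x_a,\qquad \xi\in T_\ep.
\]
The Poincar\'e dual of a torus $\{x=\text{const}\}$ is pulled back from the dual complex. It therefore lies in the piece $W_0H^n$ of the limit mixed Hodge structure \cite{Clemens}, which has dimension at most $h^{0,n}=1$. The periods of the tori over different faces are nonzero, and their ratios have modulus tending to one. So after ordering the coordinates suitably, all these tori, oriented by $d\xi$, have the same real homology class $\gamma$.

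We rescale the metric and $\phi$ by fixed constants. We scale $\Omega_t$ so that $\re\Omega_t$ has comass one and $\int_\gamma\Omega_t>0$. Then $\det D^2\phi=1$, and $(\omega_t,\Omega_t)$ converges smoothly to the semiflat structure
\[
\omega^0=\sum_a d\xi_a\wedge dy_a,\qquad \Omega^0=\bigwedge_a(d\xi_a+\ii\,dx_a),\qquad y=\nabla\phi(x).
\]
In particular $\int_\gamma\Omega_t=(1+o(1))\ep^n$. For a special Lagrangian cycle of phase $\theta$, this gives
\begin{equation}\label{massperiod}
\|S\|(X_t)=(1+o(1))\ep^n|Z(S)|,\qquad |\sin\theta|\,\|S\|(X_t)=(1+o(1))\ep^n|\im Z(S)|.
\end{equation}

\subsection{The special Lagrangian fibration}

The fibration comes from a standard perturbation argument \cite{McLean,Zhang}. We recall it in order to record the estimate we need.

\begin{lem}\label{fibration}
Let $V\Subset B$ be a ball. For small $t$ there is an embedding $\Phi_t:V\times T_\ep\to X_t$ which sends each $\{x\}\times T_\ep$ to a special Lagrangian of phase zero, and which tends to the identity in $C^1$ in the coordinates $(x,\xi)$. These embeddings agree over overlapping balls.
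\end{lem}

\begin{proof}
Given $x\in\overline V$, write $w=\ii x+\ep w'$. On $\{|\im w'|<1\}/\Z^n$, the structure $(\ep^{-2}\omega_t,\ep^{-n}\Omega_t)$ converges smoothly to the flat one with matrix $G=D^2\phi(x)$. The convergence is uniform in $x$, and the $x$-derivatives stay bounded.

Consider the graphs $\im w'=\psi(\re w')$, where $\psi:\R^n/\Z^n\to\R^n$ has mean zero. Both $\omega_t$ and $\im\Omega_t$ restrict to exact forms on such a graph. The special Lagrangian equation is thus given by a map from mean zero $C^{2,\alpha}$ functions to pairs of exact $C^{1,\alpha}$ forms. For the flat structure $\psi=0$ is a solution. The linearisation there is, up to signs, $(d,d*)$ acting on the $1$-form $G\psi$, which is an isomorphism by Hodge theory.

The implicit function theorem gives a unique small solution $\psi_x$, which is smooth by elliptic regularity. It tends to zero in $C^{2,\alpha}$, and $\partial_x\psi_x$ is bounded. Take
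\[
\Phi_t(x,\xi)=\xi+\ii\big(x+\ep\psi_x(\xi/\ep)\big).
\]
Its derivative differs from the identity by $O(|d\psi_x|+\ep|\partial_x\psi_x|)=o(1)$.
\end{proof}

We define $\pi=\pi_t$ by $\pi\circ\Phi_t=x$, and \emph{from now on we use $\Phi_t$ to define the coordinates $(x,\xi)$}. In these coordinates the fibres $\{x=\text{const}\}$ are exactly special Lagrangian of phase zero. The CY structure $(\omega,\Omega)$ and its metric are within $C^0$-distance $\eta$ of the semiflat ones, where $\eta=\eta(t)\to0$.

\subsection{Integral currents}

We use slicing, the constancy theorem, and the Federer-Fleming deformation and compactness theorems \cite{Federer,Simon}. A calibrated cycle is a stationary integral varifold. Over $V$ the curvature is bounded and the injectivity radius is at least $c\ep$. So the monotonicity formula gives, for any special Lagrangian cycle $S$,
\begin{equation}\label{density}
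\|S\|(B(p,\rho))\geq c\rho^n,\qquad p\in\supp S\cap\pi^{-1}(V),\quad \rho\leq\ep.
\end{equation}

We also need a local form of the isoperimetric inequality.

\begin{lem}\label{isoperimetric}
Let $1\leq j\leq n$ and $0<\rho\leq r$. Let $T$ be an integer rectifiable $j$-current of mass $m$ in the ball $B_r\subset\R^n$, with no boundary in $B_r$. If $\alpha$ is a $j$-form supported in $B_{r-\rho/2}$ with $|\alpha|+\rho|d\alpha|\leq1$, then
\[
|T(\alpha)|\leq C\rho^{-1}m^{1+1/j}.
\]
\end{lem}

\begin{proof}
Since $|T(\alpha)|\leq m$, we may assume $0<m\leq c_0\rho^j$ for a small dimensional constant $c_0$. For $j=n$ the constancy theorem rules this out, so let $j<n$.

Choose $r'\in(r-\rho/4,r)$ such that $T'=T\res B_{r'}$ has boundary mass at most $8m/\rho$. Apply the deformation theorem \cite[4.2.9]{Federer} with mesh $\delta=C_1m^{1/j}\leq\rho$. It gives $T'=P+\partial R+Q$, where
\begin{itemize}
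\item $P$ is an integer combination of $j$-faces of the grid, of mass at most $Cm$;
\item $R$ has mass at most $C\delta m$;
\item $Q$ is supported within distance $C\delta$ of $\partial B_{r'}$.
\end{itemize}
Choose $C_1$ so large that $Cm<\delta^j$, which forces $P=0$. Then choose $c_0$ so small that $C\delta<\rho/4$, which gives $Q(\alpha)=0$. Hence $|T(\alpha)|=|R(d\alpha)|\leq C\delta m/\rho$.
\end{proof}

\subsection{An iteration lemma}

The following is a variant of De Giorgi's iteration.

\begin{lem}\label{iteration}
Let $h\geq0$ be nondecreasing on an interval $[r_-,r_+]$ of length $d$. Let $A\geq0$, and let $\kappa(v)=a_1v^{1/2}+a_2v$ with $a_1,a_2\geq0$. Suppose
\[
h(r-\rho)\leq A+\frac{C_0}{\rho}\big(\ep+\kappa(h(r))\big)h(r),\qquad r_-\leq r-\rho<r\leq r_+.
\]
If $\kappa(h(r_+))\leq d/(32C_0)$, then $h(r_-)\leq\max\{4A,2^{-N}h(r_+)\}$, where $N=\lfloor d/(8C_0\ep)\rfloor$.
\end{lem}

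\begin{proof}
Put $h_k=2^{-k}h(r_+)$, $r_0=r_+$ and $r_{k+1}=r_k-4C_0(\ep+\kappa(h_k))$. Since $\kappa(h_k)\leq2^{-k/2}\kappa(h_0)$, we have
\[
r_0-r_N\leq d/2+14C_0\kappa(h_0)\leq d.
\]
Suppose $k<N$ and $h(r_k)\leq h_k$. If $h_k\leq4A$ we are done. Otherwise $h(r_{k+1})\leq A+h_k/4\leq h_{k+1}$, and we continue.
\end{proof}

\section{Tilt estimates and the gap theorem}\label{tiltsection}

Throughout this section we work over a fixed ball $V\Subset B$, and $t$ is small.

\subsection{The tilt identity}

We say a form has \emph{order $j$} if it lies in the ideal generated by the $j$-fold products of the $dx_a$. For instance $\omega$ and $\im\Omega$ have order one, because they vanish on the fibres. The \emph{tilt} $\tau(P)\in[0,\sqrt n]$ of an oriented $n$-plane $P$ is the Hilbert-Schmidt norm of the orthogonal projection from $P$ to the normal space of the fibre. For an $n$-form $A$ of order $j$,
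\begin{equation}\label{order}
|A(P)|\leq C|A|\,\tau(P)^j.
\end{equation}

At any point we can choose a unitary coframe $du_a+\ii\,dv_a$ such that the $dv_a$ vanish on the fibre and $\Omega=\bigwedge(du_a+\ii\,dv_a)$. Expand
\[
\Omega=\sum_{j=0}^n(\ii)^j\,\Omega_j,
\]
where the real form $\Omega_j$ has exactly $j$ factors $dv_a$. This decomposition depends only on the splitting into the tangent and normal spaces of the fibre. For the semiflat structure,
\[
\Omega^0_j=\sum_{|I|=j}dx_I\wedge*d\xi_I,
\]
which is exact for $j\geq1$. The difference $\Omega_j-\Omega^0_j$ has size $O(\eta)$, and it \emph{still has order $j$}.

\begin{lem}\label{tiltidentity}
Let $P$ be a special Lagrangian plane of phase $\theta$. Then
\[
\tau(P)^2=\sin^2\theta+\beta(P),\qquad \beta=\sum_{j\geq2}b_j(\theta)\,\Omega_j,
\]
where the $b_j$ are bounded functions of $\theta$ alone, and $b_2=-2\cos\theta$.
\end{lem}

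\begin{proof}
After rotating the coframe by an element of $SO(n)$, the plane $P$ has an oriented orthonormal basis $\cos\alpha_a\,\partial_{u_a}+\sin\alpha_a\,\partial_{v_a}$. Then $\sum\alpha_a=\theta$ modulo $2\pi$, and $\tau^2=\sum\sin^2\alpha_a$. For any real $\lambda$,
\[
\sum_j(\ii\lambda)^j\,\Omega_j(P)=\prod_a(\cos\alpha_a+\ii\lambda\sin\alpha_a).
\]
Differentiating at $\lambda=1$ gives
\[
\re\Big(e^{-\ii\theta}\sum_jj(\ii)^j\Omega_j(P)\Big)=\re\sum_a\ii\sin\alpha_a\,e^{-\ii\alpha_a}=\tau^2.
\]
Now subtract the identity $\sin\theta\,\im\Omega(P)=\sin^2\theta$. The terms $\sin\theta\,\Omega_1(P)$ cancel, and the coefficient of $\Omega_2(P)$ is $-2\cos\theta$.
\end{proof}

Let $S$ be a special Lagrangian cycle of phase $\theta$, and put $s=|\sin\theta|$. We introduce the following measures on $V$:
\[
\mu_j=\pi_*(\tau^j\|S\|),\qquad M=\mu_0,\quad F=\mu_1,\quad E=\mu_2,\quad H=E+s^2M.
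\]
On any Borel set they satisfy
\[
\mu_{j+1}\leq C\mu_j,\qquad F^2\leq EM,\qquad 2sF\leq H.
\]
We write $M(\chi)$ for $\int\chi\,dM$. When a centre is fixed, we write $M(r)$ for $M(B_r)$, and likewise for the other measures.

Let $\beta^0=\sum_{j\geq2}b_j\Omega^0_j$, and let $\chi\geq0$ be a test function on $V$. Lemma \ref{tiltidentity}, the identity $\im\Omega(P)=\sin\theta$, and (\ref{order}) give
\begin{align}
E(\chi)&=s^2M(\chi)+S(\chi\beta^0)+O(\eta E(\chi)),\label{Eidentity}\\
\sin\theta\,M(\chi)&=S(\chi\im\Omega^0)+O(\eta F(\chi)).\label{Midentity}
\end{align}
Add $2\sin\theta$ times the second identity to the first. The total error is $O(\eta H(\chi))$, so it can be absorbed, and
\begin{equation}\label{Hinequality}
H(\chi)\leq2\big|S\big(\chi(2\sin\theta\im\Omega^0+\beta^0)\big)\big|.
\end{equation}

\begin{lem}\label{compactcase}
The shadow of $S$ in $V$ equals $\supp E$. If $S$ is compactly supported in $V\times T_\ep$, then $H=0$, so $S$ is a combination of fibres.
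\end{lem}

\begin{proof}
Clearly $E$ vanishes outside the shadow. Conversely, suppose $E=0$ on an open set $W$. Then the $dx_a$ vanish on almost every tangent plane of $S$ over $W$, so $\partial(S\res\chi)=0$ for all $\chi\in C_c^\infty(W)$. By approximation, $S\res\pi^{-1}(A)$ is a special Lagrangian cycle for every Borel set $A\Subset W$. By (\ref{density}), $M(A)$ is either zero or at least $c\ep^n$. Hence $M$ is a locally finite sum of atoms in $W$. Over each atom, $S$ is an integer multiple of the fibre by the constancy theorem.

If $S$ is compactly supported, take $\chi=1$ near $\pi(\supp S)$ in (\ref{Hinequality}). The right side vanishes, because $\im\Omega^0$ and $\beta^0$ are exact.
\end{proof}

The remaining task is to localise this argument, for cycles which may extend into regions where nothing is known about the metric.

\subsection{Integration along the fibres}

For $|I|=j$ we define a $j$-current without boundary in $V$ by
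\[
T^I(\alpha)=\ep^{j-n}S(\alpha\wedge*d\xi_I).
\]
Slice $S$ by the condition $(\xi_a)_{a\notin I}=\zeta\in(\R/\ep\Z)^{n-j}$, and push the slice forward by $\pi$. For almost every $\zeta$ this gives an integer rectifiable $j$-current $T^I_\zeta$ without boundary in $V$. With the appropriate orientation, $T^I$ is the average of the $T^I_\zeta$. The Jacobian of $\pi$ on a slice is at most $C\tau^j$, so the coarea formula gives
\begin{equation}\label{slicemass}
\avg_\zeta\|T^I_\zeta\|\leq C\ep^{j-n}\mu_j.
\end{equation}

Most slices are close to their average.

\begin{lem}\label{poincare}
For any test $j$-form $\alpha$ on $V$,
\[
\avg_\zeta|T^I_\zeta(\alpha)-T^I(\alpha)|\leq C\ep^{j+1-n}\int|d\alpha|\,d\mu_{j+1}.
\]
\end{lem}

\begin{proof}
There is nothing to prove for $j=n$. Otherwise let $h(\zeta)=T^I_\zeta(\alpha)$. For a smooth function $\psi(\zeta)$ and $a\notin I$, the condition $\partial S=0$ gives
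\[
\int h\,\partial_a\psi\,d\zeta=\pm S(\alpha\wedge d\psi\wedge*d\xi_{I\cup\{a\}})=\pm S(\psi\,d\alpha\wedge*d\xi_{I\cup\{a\}}).
\]
By (\ref{order}), the total variation of $h$ is at most $C\int|d\alpha|\,d\mu_{j+1}$. Now apply the $L^1$-Poincar\'e inequality on the torus, which has side $\ep$ and volume $\ep^{n-j}$.
\end{proof}

\begin{lem}\label{fibreiso}
Let $|I|=j\geq1$, let $B_r\Subset V$, and let $\alpha$ be as in Lemma \ref{isoperimetric}. Then
\[
|S(\alpha\wedge*d\xi_I)|\leq\frac{C\ep}{\rho}\Big(1+\big(\ep^{-n}\mu_j(r)\big)^{1/j}\Big)\mu_j(r).
\]
\end{lem}

\begin{proof}
By (\ref{slicemass}), Lemma \ref{poincare} and Chebyshev's inequality, there is a $\zeta$ for which both
\[
\|T^I_\zeta\|(B_r)\leq C\ep^{j-n}\mu_j(r),\qquad |T^I_\zeta(\alpha)-T^I(\alpha)|\leq C\rho^{-1}\ep^{j+1-n}\mu_j(r).
\]
Apply Lemma \ref{isoperimetric} to $T^I_\zeta$, and multiply by $\ep^{n-j}$.
\end{proof}

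Take a cutoff $\chi$ which equals one on $B_{r-\rho}$, is supported in $B_{r-\rho/2}$, and has $|d\chi|\leq C/\rho$. We apply the lemma to constant multiples of $\chi\,dx_I$. For $j\geq2$ we use $\mu_j\leq CE$ and $v^{1/j}\leq1+v^{1/2}$. Then (\ref{Eidentity}) yields
\begin{equation}\label{Edecay}
E(r-\rho)\leq2s^2M(r)+\frac C\rho\Big(\ep+\big(\ep^{2-n}E(r)\big)^{1/2}\Big)E(r).
\end{equation}
In (\ref{Hinequality}) there is also a term with $j=1$, which is at most $C\rho^{-1}(\ep+\ep^{1-n}F(r))\,sF(r)$. Using $2sF\leq H$, we get for $s>0$
\begin{equation}\label{Hdecay}
H(r-\rho)\leq\frac C\rho\Big(\ep+\big(\ep^{2-n}H(r)\big)^{1/2}+s^{-1}\ep^{1-n}H(r)\Big)H(r).
\end{equation}

\subsection{Separation of sheets}

The last two inequalities will give exponential smallness. To pass from there to exact vanishing we need a height bound in the spirit of Allard and Almgren, with polynomial dependence on the number of sheets.

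\begin{lem}\label{separation}
Fix $B_r\Subset V$, $\Lambda\geq1$ and $a>0$. For sufficiently small $t$, if $M(r)\leq\Lambda$ and $F(r)\leq e^{-a/\ep}$, then $\supp S$ misses $\pi^{-1}(\partial B_{r'})$ for some $r'\in(r/2,r)$.
\end{lem}

\begin{proof}
We use the integral $0$-currents $T_\zeta=T^\emptyset_\zeta$ and their average $T$. By (\ref{slicemass}), there is an integer $N$ comparable to $\Lambda\ep^{-n}$ such that for at least two thirds of the $\zeta$, the current $T_\zeta$ has fewer than $N$ points in $B_r$.

Divide $B_r\setminus B_{r/2}$ into $N$ shells of width $\delta=r/(2N)$. Let $0\leq\chi_l\leq1$ be supported inside the $l$-th shell and equal to one on its middle third, with $|d\chi_l|\leq C/\delta$. Lemma \ref{poincare} gives
\[
\avg_\zeta\sum_l|T_\zeta(\chi_l)-T(\chi_l)|\leq C\delta^{-1}\ep^{1-n}F(r).
\]
Choose $\zeta$ so that the sum is at most three times this bound, and $T_\zeta$ has fewer than $N$ points in $B_r$. Then $T_\zeta(\chi_l)=0$ for some $l$. For this $l$,
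\[
|S(\chi_l\,d\xi)|=\ep^n|T(\chi_l)|\leq C\ep\delta^{-1}F(r).
\]

The restriction of $\Omega$ to the fibres is $v\,d\xi$ for a real function $\frac12\leq v\leq2$, and $\Omega-v\,d\xi$ has order one. On a tangent plane $P$ of $S$, the identity $\re(e^{-\ii\theta}\Omega)(P)=1$ therefore implies $\cos\theta\,d\xi(P)\geq\frac12-C\tau(P)$. Hence
\[
M(\chi_l)\leq C(1+\ep\delta^{-1})F(r),
\]
which is exponentially small. If $\supp S$ had a point over the middle sphere of the $l$-th shell, then (\ref{density}) would give $M(\chi_l)\geq c\min(\delta,\ep)^n$. This lower bound is polynomial in $\ep$, a contradiction for small $t$.
\end{proof}

\subsection{The gap theorem}

\begin{prop}\label{smalltilt}
There is $c_1>0$, depending only on $V$ and $\phi$, with the following property. Fix $B_r\Subset V$ and $\Lambda\geq1$, and let $t$ be sufficiently small. Suppose
\[
M(r)\leq\Lambda\ep^{n-2},\qquad E(r)\leq c_1r^2\ep^{n-2}.
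\]
\begin{enumerate}
\item We have $E(r/2)\leq8s^2M(r)+e^{-a/\ep}$, for some $a>0$ independent of $t$ and $S$.
\item If also $sM(r)\leq c_1r\ep^{n-1}$, then $S$ is a finite combination of fibres over $B_{r/8}$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first item, apply Lemma \ref{iteration} to (\ref{Edecay}) on $[r/2,r]$, with $A=2s^2M(r)$. The smallness hypothesis of that lemma holds for small $c_1$, since $(\ep^{2-n}E(r))^{1/2}\leq c_1^{1/2}r$.

For the second item, we claim that $H(r/4)$ is exponentially small. If $s^2M(r)\leq e^{-a/\ep}$, this follows from the first item. Otherwise $s>0$ and $H(r/2)\leq10s^2M(r)$, so
\[
\big(\ep^{2-n}H(r/2)\big)^{1/2}+s^{-1}\ep^{1-n}H(r/2)\leq(10c_1r\ep)^{1/2}+10c_1r.
\]
For small $c_1$ and $\ep$, Lemma \ref{iteration} then applies to (\ref{Hdecay}) on $[r/4,r/2]$ with $A=0$. This proves the claim.

Since $F^2\leq EM$, the quantity $F(r/4)$ is exponentially small as well. By Lemma \ref{separation} there is $r'\in(r/8,r/4)$ such that $S\res\pi^{-1}(B_{r'})$ is a special Lagrangian cycle with compact support in $V\times T_\ep$. By Lemma \ref{compactcase} it is a combination of fibres.
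\end{proof}

\begin{proof}[Proof of Theorem \ref{gapthm}]
Cover $K$ by finitely many balls $B_{r/8}$, with each $B_r$ compactly contained in some ball $V\Subset B$. By (\ref{massperiod}), the hypotheses give $M(r)\leq Cc\,\ep^{n-2}$ and $sM(r)\leq Cc\,\ep^{n-1}$. Also $E\leq nM$. For small $c$, the second item of Proposition \ref{smalltilt} applies on each ball.
\end{proof}

\begin{proof}[Proof of Corollary \ref{uniquecor}]
The class $\gamma$ has a calibrated representative, so every mass minimiser $S$ in it is calibrated, with $Z(S)=1$. If $S$ passes through a point over $K$, then by Theorem \ref{gapthm} it contains the fibre through that point with positive multiplicity. One copy of the fibre already accounts for all the mass of $S$.
\end{proof}

\section{Tropical limits}\label{tropsection}

\subsection{A criterion for polyhedrality}

In this section $\R^n$ has coordinates $y$ and standard basis $\mathbf e_a$. Let $(T^I)_{|I|=j}$ be locally integer rectifiable $j$-currents without boundary in an open subset of $\R^n$. We regard $T=\sum T^I\mathbf e_I$ as a \emph{cycle with coefficients in $\Lambda^j\Z^n$}. Tangent planes of rectifiable sets agree almost everywhere on overlaps, so we can write
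\[
T(\alpha)=\int_R\alpha(p)\,\nu\,d\Hd^j.
\]
Here $R$ is a rectifiable set, $p$ is a unit simple $j$-vector orienting its tangent plane, and $\nu$ takes values in $\Lambda^j\Z^n\setminus\{0\}$.

We call $T$ \emph{effective} if $\nu$ is almost everywhere a positive multiple of $p$. A tropical $j$-cycle gives an example, where $\nu$ is the weight times the primitive tangent $j$-vector. In that case $\partial T=0$ is the balancing condition.

The converse is a tropical counterpart of King's theorem \cite{King}. In codimension one it is essentially the description of tropical hypersurfaces by convex functions, \emph{cf.} \cite{Lagerberg}.

\begin{lem}\label{polyhedral}
An effective cycle $T$ is a tropical $j$-cycle.
\end{lem}

\begin{proof}
For $j=n$ this is the constancy theorem, so let $j<n$. For a compactly supported vector field $Y$,
\[
0=\sum_IT^I(d\,\iota_Ydy_I)=\int_R|\nu|\,\mathrm{div}_RY\,d\Hd^j.
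\]
Thus $|\nu|\Hd^j\res R$ is a stationary varifold for the Euclidean metric, with density at least one. By the monotonicity formula its support $\Sigma$ has locally finite $\Hd^j$-measure, and $|\nu|$ is locally essentially bounded. Since $\nu$ is integral, only finitely many tangent planes occur locally, up to a null set.

We work near a point of $\Sigma$, which we take as the origin. Choose a small $\rho$ with $\Hd^j(\Sigma\cap\partial B_\rho)=0$. Almost every linear subspace of codimension $j$ misses the compact set $\Sigma\cap\partial B_\rho$ and is transverse to the finitely many tangent planes. Both conditions are open, so we may take the subspace to be the kernel of an integral linear map $\ell=(\ell_1,\dots,\ell_j)$. Complete these to linearly independent integral forms $\ell_1,\dots,\ell_n$. For a small ball $D\subset\R^j$ around the origin, $\ell$ is proper from $\Sigma\cap B_\rho\cap\ell^{-1}(D)$ to $D$. We restrict $T$ to this set.

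Fix $b>j$, and push forward both the currents and the coefficients by $(\ell,\ell_b)$. This gives an effective cycle $T'$ in $D\times\R$. There is no cancellation, and $(\ell,\ell_b)$ is injective on the tangent planes. So by the area formula, null sets for $T'$ pull back to null sets for $T$.

Identify the coefficient of $T'$ with an integral covector $q$ annihilating the tangent hyperplane. Each component of $T'$ is an integral cycle of codimension one in a convex domain, so it bounds an integer valued BV function. Hence there are such functions $f_1,\dots,f_{j+1}$ with
\[
\partial_kf_l=\frac{q_kq_l}{|q|}\,\Hd^j\res R',
\]
where $R'$ carries $T'$. This matrix of measures is symmetric and positive semidefinite, so $(f_l)$ is the gradient of a convex function. A convex function whose gradient is integral almost everywhere is locally the maximum of finitely many affine functions with integral slopes.

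After shrinking $D$, it follows that $T'$ is carried by finitely many affine hyperplanes with rational slopes. Those which are not graphs over $D$ carry no mass, because $\ell$ is injective on the tangent planes of $T$. So almost everywhere on $R$ near the origin, $\ell_b$ equals one of finitely many affine functions of $\ell$ with rational slopes.

This holds for every $b>j$. Therefore near the origin $\Sigma$ lies in a finite union of affine $j$-planes with rational slopes. Subdivide this union into a polyhedral complex. By the constancy theorem, $\nu$ is constant on each oriented open $j$-cell.
\end{proof}

\subsection{Limit cycles}

Now let $S_i$ be special Lagrangian cycles in $X_{t_i}$ with $t_i\to0$. We drop the index $i$ from $\ep,\theta,s$ and the measures, and we use $y=\nabla\phi$ as coordinates on $V$. Let $\langle\cdot,\cdot\rangle_\phi$ be the inner product on $j$-vectors induced by the Hessian metric. In these coordinates that metric has matrix $(D^2\phi)^{-1}$.

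\begin{lem}\label{limitcycle}
Let $j\geq1$, and suppose the measures $\ep^{j-n}\mu_j$ are locally bounded on an open set $W\subset V$. Along a subsequence, the currents $T^I$ with $|I|=j$ converge on $W$ to a cycle with coefficients in $\Lambda^j\Z^n$, for which $\nu$ is almost everywhere a real multiple of $p$. For any test function $\chi$ on $W$,
\[
\ep^{j-n}S_i(\chi\Omega^0_j)\to\int_R\chi\,\langle p,\nu\rangle_\phi\,d\Hd^j,\qquad \ep^{j-n}S_i(\chi\Omega^0_l)\to0\quad(l>j).
\]
\end{lem}

\begin{proof}
The masses of the $T^I$ are locally bounded, so we may assume they converge weakly. Work in a ball compactly contained in $W$. Choose test forms $\alpha_k$ with $|d\alpha_k|\leq1$ which span a dense subspace. By (\ref{slicemass}) and Lemma \ref{poincare}, for each $i$ there is a slice $T^I_\zeta$ of uniformly bounded mass with
\[
\sum_k2^{-k}|T^I_\zeta(\alpha_k)-T^I(\alpha_k)|\leq C\ep.
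\]
These slices have the same limit as $T^I$. By the Federer-Fleming compactness theorem, the limit is an integer rectifiable cycle.

Next we use the Lagrangian condition to show that $\nu$ is a multiple of $p$; we may assume $j<n$. Let $\alpha$ be a test $(j-1)$-form, and let $J=\{a_0<\dots<a_j\}$. We have $S_i(\omega\wedge\alpha\wedge*d\xi_J)=0$. The form $(\omega-\omega^0)\wedge\alpha$ has order $j$ and size $O(\eta)$, so
\[
\ep^{j-n}S_i(\omega^0\wedge\alpha\wedge*d\xi_J)\to0.
\]
Since $d\xi_{a_k}\wedge*d\xi_J=(-1)^{j-k}*d\xi_{J\setminus\{a_k\}}$, and $\alpha$ is arbitrary, we find almost everywhere
\[
\sum_k(-1)^k\,(dy_{a_k}\wedge\alpha)(p)\,\nu_{J\setminus\{a_k\}}=0.
\]
As $J$ varies, this says $v_\alpha\wedge\nu=0$, where $v_\alpha=\sum_a(dy_a\wedge\alpha)(p)\,\mathbf e_a$. The vectors $v_\alpha$ span the plane of $p$, so $\nu$ is a multiple of $p$.

For the first limit, note that $\ep^{j-n}S_i(\chi\Omega_j^0)=\sum_IT^I(\chi\,dx_I)$. Since $dx=(D^2\phi)^{-1}dy$, we have $\sum_I\nu_I\,dx_I(p)=\langle p,\nu\rangle_\phi$.

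For $l>j$ we have $\mu_l\leq C\ep^{n-j}$ locally. Lemma \ref{fibreiso} and a partition of unity then give
\[
\ep^{j-n}|S_i(\chi\Omega^0_l)|\leq C(\ep+\ep^{1-j/l})\to0.\qedhere
\]
\end{proof}

\subsection{Convergence of the shadows}

\begin{proof}[Proof of Theorem \ref{tropthm}]
By a diagonal argument it suffices to work over one ball $V\Subset B$. By (\ref{massperiod}) and (\ref{periodbound}),
\[
M(V)\leq C\ep^{n-2},\qquad sM(V)\leq C\ep^{n-1}.
\]
We pass to subsequences freely. In particular we assume that $\theta\to\theta_\infty$, and that $\sin\theta$ does not change sign along the sequence.

\emph{The surface.} Since $E\leq nM$, the measures $\ep^{2-n}E$ converge to a measure $\lambda_2\geq0$, and Lemma \ref{limitcycle} applies with $j=2$. Also $\ep^{2-n}s^2M\to0$. Passing to the limit in (\ref{Eidentity}) gives
\[
\lambda_2=-2\cos\theta_\infty\,\langle p,\nu\rangle_\phi\,\Hd^2\res R.
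\]
If $\cos\theta_\infty=0$, then $\lambda_2=0$. Otherwise $\langle p,\nu\rangle_\phi$ has a fixed sign, so the limit cycle or its negative is effective. By Lemma \ref{polyhedral}, in both cases $C_2:=\supp\lambda_2$ is a tropical surface, possibly empty.

\emph{The curve.} On a ball $B_r\Subset V\setminus C_2$ we have $\ep^{2-n}E(r)\to0$. So the first item of Proposition \ref{smalltilt} applies for large $i$, and
\[
F(r/2)\leq\big(E(r/2)M(r)\big)^{1/2}\leq CsM(r)+Ce^{-a/(2\ep)}\leq C\ep^{n-1}.
\]
This gains a factor $\ep$ over the trivial bound $F\leq CM$, so Lemma \ref{limitcycle} applies with $j=1$ on $V\setminus C_2$. Let $\lambda_1\geq0$ be the limit of $\ep^{1-n}sM$ there. Passing to the limit in (\ref{Midentity}) gives
\[
\lambda_1=\pm\langle p,\nu\rangle_\phi\,\Hd^1\res R
\]
with a fixed sign, where $R,p,\nu$ now refer to the one-dimensional limit. By Lemma \ref{polyhedral}, $C_1:=\supp\lambda_1$ is a tropical curve in $V\setminus C_2$.

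\emph{Hausdorff convergence.} On a ball $B_r\Subset V\setminus(C_2\cup C_1)$, both $\ep^{2-n}E(r)$ and $\ep^{1-n}sM(r)$ tend to zero. By the second item of Proposition \ref{smalltilt}, the shadow misses $B_{r/8}$ for large $i$.

Conversely, let $W$ be a small open set. If $W$ meets $C_2$, then $E(W)>0$ for large $i$, so the shadow meets $W$. If $W$ meets $C_1$, then $sM(W)>0$ for large $i$. In that case $S_i$ is nonzero over $W$, and its phase is not that of a fibre with either orientation, so again the shadow meets $W$.
\end{proof}

\subsection{Threefolds}

\begin{proof}[Proof of Corollary \ref{threefoldcor}]
If $\Gamma\cdot\gamma\neq0$, then $S_i$ meets every fibre for homological reasons. So suppose $\Gamma\cdot\gamma=0$. We need to check (\ref{periodbound}).

Identify $H_3(X_t,\Q)$ with $H^3(X_t,\Q)$, and let $Q$ be the intersection form. Let $N$ be the logarithm of the monodromy, which is unipotent by semistability, and let $W_\bullet$ be its weight filtration. By section \ref{semiflat} we have $W_0=\Q\gamma$. This exhausts the one-dimensional graded piece $\mathrm{Gr}_F^0$ of the limit Hodge filtration. So no class of type $(0,1)$ occurs, and $W_1=W_0$. Now $\Gamma\in W_0^\perp=W_5$, hence
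\[
N^2\Gamma=q\gamma\quad\text{for some }q\in\Q,\qquad N^3\Gamma=0.
\]

Put $u=\log t/(2\pi\ii)$. By Schmid's nilpotent orbit theorem \cite{Schmid}, the class $[\Omega_t]$ is proportional to $e^{uN}a(t)$, where $a(t)$ is holomorphic at $t=0$ and $a(0)$ spans the limit $F^3$. The space $\mathrm{Gr}^W_6$ is nonzero and of type $(3,3)$, so $a(0)\notin W_5$. This means $Q(a(0),\gamma)\neq0$. Using $N\gamma=0$, we obtain
\[
Z=\frac{Q(a(t),e^{-uN}\Gamma)}{Q(a(t),\gamma)}=\frac q2\,u^2+O(|u|).
\]
In a fixed sector $u=\ii\,\ep^{-1}+O(1)$. Thus $|Z|=O(\ep^{-2})$, and since $q$ is real, $|\im Z|=O(\ep^{-1})$.
\end{proof}

\section{Further directions}\label{further}

\subsection{Sharpness}\label{sharp}

Take the product of Tate curves $X_t=(\C^*/t^{\Z})^n$ with $t>0$. This is the flat torus $(\R/\Z)^n\times T_\ep$, with $y=x$. For $j=1,2$ the subtori
\[
L_j(b)=\{\xi_1=\dots=\xi_j=0,\ (x_{j+1},\dots,x_n)=b\}
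\]
are special Lagrangian, with $Z(L_1)=\ii\,\ep^{-1}$ and $Z(L_2)=-\ep^{-2}$. So neither threshold in Theorem \ref{gapthm} can be raised by more than a constant factor.

Now take sums of $N_t$ translates of $L_1$, where $N_t\to\infty$ arbitrarily slowly. These violate only the second bound in (\ref{periodbound}). Their shadows can be made to converge to $(\R/\Z)\times A$ for any nonempty closed set $A$. For $n\geq3$, sums of translates of $L_2$ violate only the first bound, and likewise have non-polyhedral limits. So both growth rates in Theorem \ref{tropthm} are optimal.

\subsection{Open problems}

The following questions are not settled here.

\begin{itemize}
\item For $n\geq4$, one expects special Lagrangians in a fixed homology class to have tropical limits of every dimension. The examples above show that bounds on the period at a single $t$ cannot prove this, so further global information is needed.

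\item When $Z(S_i)$ is real, Theorem \ref{tropthm} allows up to $O(|\log|t||^2)$ whole fibres outside the shadow. For a fixed class their number should be bounded. This would be mirror to the Bogomolov inequality.

\item The tropical cycles are constructed only over $B$. To extend them across the rest of the skeleton, and to recover the homology class from them, requires some control of the CY metric near the singular fibres.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AI} M. Abouzaid, Y. Imagi. Nearby special Lagrangians. arXiv:2112.10385.
\bibitem{BL} H. Blum, Y. Liu. Valuative independence for Calabi-Yau varieties. arXiv:2604.27890.
\bibitem{CLL} S.-K. Chiu, Y. Li, Y.-S. Lin. From tropical curves to special Lagrangians. arXiv:2509.04843.
\bibitem{Clemens} C. H. Clemens. Degeneration of K\"ahler manifolds. Duke Math. J. 44 (1977).
\bibitem{Federer} H. Federer. Geometric measure theory. Springer, 1969.
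\bibitem{He} S. He. The branched deformations of the special Lagrangian submanifolds. Geom. Funct. Anal. 33 (2023).
\bibitem{King} J. King. The currents defined by analytic varieties. Acta Math. 127 (1971).
\bibitem{Lagerberg} A. Lagerberg. Super currents and tropical geometry. Math. Z. 270 (2012).
\bibitem{LiNA} Y. Li. Metric SYZ conjecture and non-archimedean geometry. Duke Math. J. 172 (2023).
\bibitem{LiVal} Y. Li. Valuative independence and metric SYZ conjecture. arXiv:2605.00516.
\bibitem{LiCal} Y. Li. Calibrated submanifolds, adiabatic limit, and gradient graphs. arXiv:2608.19700.
\bibitem{Matessi} D. Matessi. Lagrangian pairs of pants. Int. Math. Res. Not. (2021).
\bibitem{McLean} R. McLean. Deformations of calibrated submanifolds. Comm. Anal. Geom. 6 (1998).
\bibitem{Mikhalkin} G. Mikhalkin. Examples of tropical-to-Lagrangian correspondence. Eur. J. Math. 5 (2019).
\bibitem{Parker} B. Parker. Holomorphic curves in Lagrangian torus fibrations. Ph.D. thesis, Stanford University, 2005.
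\bibitem{Schmid} W. Schmid. Variation of Hodge structure: the singularities of the period mapping. Invent. Math. 22 (1973).
\bibitem{Simon} L. Simon. Lectures on geometric measure theory. Australian National University, 1983.
\bibitem{SYZ} A. Strominger, S.-T. Yau, E. Zaslow. Mirror symmetry is T-duality. Nuclear Phys. B 479 (1996).
\bibitem{TY} R. Thomas, S.-T. Yau. Special Lagrangians, stable bundles and mean curvature flow. Comm. Anal. Geom. 10 (2002).
\bibitem{Zhang} Y. Zhang. Collapsing of Calabi-Yau manifolds and special Lagrangian submanifolds. Univ. Iagel. Acta Math. 54 (2017).
\end{thebibliography}

\end{document}
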